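\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Gaps between lengths of geodesics]{Sharp gaps between lengths of geodesics on prox-regular sets and Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lengths of the weak geodesics joining two points $x,y$ of a compact, connected, noncontractible prox-regular set of dimension $n\geq 2$ have no gap longer than $2nR$, where $R$ is the largest intrinsic distance from $y$. In particular, any two points of a closed Riemannian $n$-manifold of diameter $D$ are joined by $k$ geodesics of length at most $2nkD$. This replaces the quadratic bound of Nabutovsky and Rotman by a linear one. Smooth metrics on spheres show that the constant $2n$ in the gap estimate is optimal in every dimension, and that no bound in terms of $k$ and $D$ alone is possible.
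\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec1}

One of the first successes of Morse theory is Serre's theorem that any two points of a closed connected Riemannian manifold are joined by infinitely many geodesics \cite{Serre}. Schwarz \cite{Schwarz} showed that $k$ of them can be found with length at most $Ck$, where $C$ depends on the metric. It is then natural to ask how much of the geometry is needed to control $C$. The difficulty is that the minimax values of the length are not bounded in terms of the diameter, even on the two-sphere; see \cite{FK,Lio}.

Nevertheless, there are bounds which involve only the dimension $n$ and the diameter $D$. Rotman \cite{Rotman} proved that every point is the base point of a nonconstant geodesic loop of length at most $2nD$. Nabutovsky and Rotman proved that any two points are joined by two geodesics of length at most $2nD$ \cite{NR2}, and by $k$ geodesics of length at most $4nk^2D$ \cite{NR3}. The last estimate is the best general one that we know of. Bounds linear in $k$ were found on the two-sphere, namely $22kD$ in \cite{NR4} and then $8kD$ in \cite{Cheng}. In higher dimensions they were found with constants depending on lower bounds for curvature and volume \cite{BCRS}. Round spheres suggest the bound $kD$, see \cite{NR1}, but this fails for $k=2$ on some Zoll surfaces \cite{BCK}. These works leave two questions open: whether there is a bound of the form $c(n)kD$, and whether the dimension is needed at all.

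The multiplicity problem has also been studied on sets which are not smooth manifolds. Geodesics with obstacles were treated in \cite{MS}, and Canino \cite{Canino} developed a critical point theory for geodesics on $p$-convex subsets of Euclidean space. In a Riemannian manifold the corresponding sets are the prox-regular ones. They include submanifolds with boundary and with convex corners, as well as sets whose dimension varies from point to point. Ferrera, Pouryayevali and Radmanesh \cite{FPR} defined weak geodesics on such a set $S$ by the inclusion
\[
D_t\dot\gamma(t)\in N^P_S(\gamma(t)),
\]
and identified them with the viscosity critical points of the energy.

The present paper answers both questions, and the first one in the generality of prox-regular sets. Let $S$ be compact, connected, noncontractible and prox-regular, of dimension at most $n$, where $n\geq 2$. Let $d$ be its intrinsic distance and $R(y)=\max_{z\in S}d(y,z)$. We prove that for all $x,y\in S$ and every $\ell\geq d(x,y)$ there is a weak geodesic from $x$ to $y$ whose length lies in
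\begin{equation}\label{gap}
\big(\ell,\ \ell+2nR(y)\big].
\end{equation}
Consequently $x$ and $y$ are joined by $k$ weak geodesics, of pairwise different lengths, none longer than
\begin{equation}\label{linear}
d(x,y)+2n(k-1)R(y)\leq 2nkD.
\end{equation}
Neither the curvature nor the constant of prox-regularity enters these estimates. On a closed manifold, Rotman's theorem is the case $x=y$, $\ell=0$ of \eqref{gap}, and for surfaces \eqref{linear} gives $(4k-3)D$.

We also construct smooth metrics on $\Sph^n$ with a point $p$ at which the shortest nonconstant geodesic loop has length arbitrarily close to $2nR(p)$. Thus the constant in \eqref{gap} is optimal. Since $D\leq 2R(p)$, the second shortest geodesic between two points can have length almost $nD$, so the dimension cannot be removed.

The proof of \eqref{gap} does not estimate any minimax value. If the lengths have a long gap, then attaching a loop of length about $2R(y)$ is a homotopy equivalence of the space of paths below the gap. We use these equivalences as transition functions of a quasifibration over $S$. Its existence forces the whole loop space of $S$ to have finite-dimensional homology, against Serre's theorem. The device of joining the end of a path to a base point, at a cost of twice the diameter for each dimension, comes from \cite{Rotman,NR3}. A related passage from local to global estimates, for sheaves, appears in \cite{GV}. The examples were suggested by the fact that a closed billiard trajectory in a convex body cannot be translated into its interior; see \cite{BB}.

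Section \ref{sec2} collects the facts that we need about prox-regular sets and from homotopy theory. In Section \ref{sec3} we study spaces of paths of bounded length and construct the quasifibration. The estimates \eqref{gap} and \eqref{linear} are proved in Section \ref{sec4}, and Section \ref{sec5} contains the examples.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries and notations}\label{sec2}

We write $I=[0,1]$. Spaces of paths carry the uniform topology, dimension means covering dimension, and homology is singular homology with coefficients in a field $\FF$. The space of loops in $X$ based at $z$ is denoted by $\Omega(X,z)$.

Let $S$ be a closed subset of a smooth Riemannian manifold $M$. The proximal normal cone $N^P_S(x)$ consists of the vectors $v\in T_xM$ for which there is $\sigma>0$ such that
\[
\langle v,\exp_x^{-1}z\rangle\leq\sigma\,\|\exp_x^{-1}z\|^2
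\]
for all $z\in S$ near $x$. The set $S$ is \emph{prox-regular} if each of its points has a neighborhood in which one $\sigma$ serves for all $x,z\in S$ and all unit vectors $v\in N^P_S(x)$. Following \cite{FPR}, a \emph{weak geodesic} on $S$ is a curve $\gamma\in W^{2,2}(I,M)$ with values in $S$ such that $D_t\dot\gamma(t)\in N^P_S(\gamma(t))$ for almost every $t$. For $S=M$ these are the usual geodesics.

In a metric space, a \emph{geodesic} will mean a curve of constant speed which is locally a shortest path. Constant curves are allowed. Our arguments use only the following property of prox-regular sets.

\begin{definition}\label{def}
A compact metric space $(X,d)$ of finite dimension has \emph{unique short geodesics} if any two points $z,z'$ are joined by a path of length $d(z,z')$, and there is $r>0$ such that this path, parametrized on $I$ with constant speed, is unique whenever $d(z,z')\leq r$.
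\end{definition}

By the Arzel\`a--Ascoli theorem, these unique paths depend continuously on their end points. Hence small balls of $X$ are contractible, and $X$ is a Euclidean neighborhood retract; see \cite[Theorem A.7]{Hatcher}.

\begin{proposition}\label{prox}
Let $S\subset M$ be compact, connected and prox-regular, and let $d$ be its intrinsic distance. Then $d$ induces the topology of $S$, the space $(S,d)$ has unique short geodesics, and every geodesic $\gamma:I\to(S,d)$ is a weak geodesic on $S$.
\end{proposition}

\begin{proof}
The metric projection onto $S$ is single-valued and locally Lipschitz on a neighborhood of $S$ \cite{PR}. Projecting short geodesics of $M$, we see that $d$ is finite and locally comparable to the distance of $M$. So $(S,d)$ is a compact length space with the original topology. Since $S$ has positive reach, $(S,d)$ has curvature bounded above in the sense of Alexandrov \cite[Theorem 1.1]{Lytchak}. Together with compactness, this gives the number $r$.

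A shortest path of constant speed minimizes the energy among the curves in $S$ with the same end points. It is therefore a viscosity critical point of the energy, and such points are weak geodesics by \cite[Theorem 4.3]{FPR}; see also \cite{Canino}. Being a weak geodesic is a local property, invariant under affine changes of parameter, and the last assertion follows.
\end{proof}

Noncontractibility is used through the following form of Serre's theorem.

\begin{lemma}\label{serre}
Let $X$ be a compact connected Euclidean neighborhood retract which is not contractible. Then $H_*(\Omega(X,z);\FF)$ has infinite dimension for some field $\FF$.
\end{lemma}

\begin{proof}
If $\pi_1(X)$ is infinite, this holds in degree zero. Otherwise the universal cover $\tilde X$ is a compact Euclidean neighborhood retract. It is not contractible, for then every deck transformation would have a fixed point and $X=\tilde X$. Thus, for some $\FF$, the reduced homology of $\tilde X$ is nonzero, and it vanishes in large degrees. By \cite[Chapter IV]{Serre}, the loop space of a simply connected space with these two properties has nonzero homology in infinitely many degrees. The loop space of $\tilde X$ is a component of $\Omega(X,z)$.
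\end{proof}

A surjective map $\pi:E\to W$ is a \emph{quasifibration} if for every $z\in W$ the inclusion of the fiber $E_z$ in the homotopy fiber
\[
\Phi_z=\{(v,\alpha): v\in E,\ \alpha \text{ is a path in } W \text{ from } \pi(v) \text{ to } z\}
\]
is a weak homotopy equivalence. We put $E|_U=\pi^{-1}(U)$. The following facts are standard; see \cite{DT,May} and \cite[Section 4.K]{Hatcher}.
\begin{itemize}
\item[(Q1)] If $U,V\subset W$ are open and $\pi$ is a quasifibration over $U$, $V$ and $U\cap V$, then it is one over $U\cup V$.
\item[(Q2)] Let $E'\to E$ be a map over $W$ which is a weak equivalence on every fiber. Then any two of the following statements imply the third: $E'\to W$ is a quasifibration; $E\to W$ is a quasifibration; $E'\to E$ is a weak equivalence.
\item[(Q3)] Given maps $C\leftarrow A\to B$, where $A\to B$ is a weak equivalence, the inclusion of $C$ in the double mapping cylinder is a weak equivalence.
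\end{itemize}

Finally, let $K$ be a compact metric space of dimension at most $q$. For every $\delta>0$ we can write
\begin{equation}\label{cover}
K=V_0\cup\dots\cup V_q,
\end{equation}
where each $V_j$ is a finite disjoint union of open sets of diameter less than $\delta$. To see this, map $K$ to the nerve of a fine open cover of multiplicity at most $q+1$. Then let $V_j$ be the preimage of the union of the open stars, in the barycentric subdivision, of the barycenters of the $j$-simplices.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Spaces of short paths}\label{sec3}

In this section $X$ has unique short geodesics, $r$ is as in Definition \ref{def}, and $x,y\in X$ are arbitrary. A \emph{path of duration} $t>0$ is a $1$-Lipschitz map $[0,t]\to X$. We write $\gamma\sigma$ for the concatenation of two such paths, so that durations add, and $\bar\sigma$ for the reverse of $\sigma$. A constant path of duration $t$ is denoted by $1_t$.

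Let $P_t$ be the space of paths of duration $t$ which start at $x$, and let $\Omega_t\subset P_t$ consist of those which end at $y$. The space $\Omega_t$ is compact, and it is nonempty for $t\geq d(x,y)$. A linear change of parameter identifies it with the set of $t$-Lipschitz elements of the space $C(x,y)$ of all continuous paths $I\to X$ from $x$ to $y$. For $s<t$ the resulting inclusion $\Omega_s\subset\Omega_t$ is homotopic to
\[
\iota:\Omega_s\to\Omega_t,\qquad \iota(\gamma)=\gamma\,1_{t-s},
\]
as one sees by interpolating linearly between the two changes of parameter.

We begin with Birkhoff's curve shortening, for which paths are parametrized on $I$. Fix $T>d(x,y)$ and an integer $m\geq 2$ with $2T/m\leq r$. For $0<i<m$ and $\theta\in I$, let $B_i^\theta:\Omega_T\to\Omega_T$ replace the restriction of a path to $[(i-1)/m,(i-1+2\theta)/m]$ by the shortest path of constant speed with the same end points. This operation is continuous in $\theta$ and in the path, and it does not increase Lipschitz constants. Hence
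\[
B=B^1_{m-1}\circ\dots\circ B^1_1
\]
is homotopic to the identity by a homotopy which preserves $\Omega_t$ for every $t\leq T$. Each $B\gamma$ is a \emph{polygon}, that is, a shortest path of constant speed on every interval $[(i-1)/m,i/m]$.

\begin{lemma}\label{finite}
The inclusion $\Omega_T\subset C(x,y)$ induces a map of finite rank on total homology.
\end{lemma}

\begin{proof}
Let $U\subset X^{m-1}$ be the open set of those $(z_1,\dots,z_{m-1})$ for which consecutive points of $x,z_1,\dots,z_{m-1},y$ are at distance less than $r$. Joining these points gives a map $U\to C(x,y)$. The inclusion is homotopic to $B$, which factors through a compact subset of $U$. Now $U$ is a retract of an open subset $U'$ of a Euclidean space, and every compact subset of $U'$ lies in a finite polyhedron contained in $U'$. So $B$ factors through a finite polyhedron.
\end{proof}

\begin{lemma}\label{deform}
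There is a compact set $\Sigma\subset[0,T]$, consisting of lengths of geodesics from $x$ to $y$, such that $\iota:\Omega_s\to\Omega_t$ is a homotopy equivalence whenever $0<s<t\leq T$ and $[s,t]\cap\Sigma=\emptyset$.
\end{lemma}

\begin{proof}
For $\gamma\in\Omega_T$ put $z_i=\gamma(i/m)$ and
\[
F(\gamma)=\sum_{i=1}^m d(z_{i-1},z_i)^2,\qquad \mu(\gamma)=m\max_i d(z_{i-1},z_i).
\]
Both functions are continuous, and on polygons $\mu$ is the Lipschitz constant. We have $F(B^1_i\gamma)\leq F(\gamma)$. Equality holds only if $z_i$ is the midpoint of the shortest path from $z_{i-1}$ to $z_{i+1}$, and then $B_i^1$ moves no vertex. So a polygon with $F(B\gamma)=F(\gamma)$ is a geodesic of length $\mu(\gamma)$. We define
\[
\Sigma=\{\mu(\gamma):\gamma\in B(\Omega_T),\ F(B\gamma)=F(\gamma)\}.
\]

Suppose that $[s,t]\cap\Sigma=\emptyset$, and let $\gamma\in\Omega_t$. The sequence $F(B^k\gamma)$ is nonincreasing, so any limit point $\gamma_\infty$ of $B^k\gamma$ satisfies $F(B\gamma_\infty)=F(\gamma_\infty)$. Hence $\mu(\gamma_\infty)\in\Sigma\cap[0,t]$, and $\mu(B^k\gamma)<s$ for some $k\geq1$. This condition is open in $\gamma$ and persists when $k$ increases. By compactness, $B^k(\Omega_t)\subset\Omega_s$ for some $k$. Since $B^k$ is homotopic to the identity both on $\Omega_t$ and on $\Omega_s$, it is a homotopy inverse of the inclusion.
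\end{proof}

We now examine the consequences of a long gap in $\Sigma$. Fix an integer $q\geq2$ and numbers $a>d(x,y)$ and $\rho>0$, and put
\[
a_j=a+2j\rho,\qquad G_j=\Omega_{a_j}\qquad(0\leq j\leq q).
\]
For the rest of the section we assume that
\begin{equation}\label{hyp}
\iota:G_j\to G_{j+1}\ \text{ is a homotopy equivalence for } 0\leq j<q.
\end{equation}
If $\sigma$ has duration $t$ and $\theta\in I$, we write $\sigma^\theta(s)=\sigma(\min\{s,\theta t\})$. Then $\sigma^\theta\overline{\sigma^\theta}$ is a homotopy from $1_{2t}$ to $\sigma\bar\sigma$ through loops of duration $2t$.

\begin{lemma}\label{loops}
Let $\omega$ be a loop at $y$ of duration $2\rho$. Then the map $c_\omega:G_j\to G_{j+1}$, $c_\omega(\gamma)=\gamma\omega$, is a homotopy equivalence for $0\leq j<q$.
\end{lemma}

\begin{proof}
Use \eqref{hyp} to identify all the spaces $G_j$ with $G_0$ in the homotopy category. Sliding a constant piece along $\omega$ shows that $c_\omega\iota\simeq\iota c_\omega$. So the maps $c_\omega$, for the different values of $j$, become one and the same endomorphism of $G_0$. As maps $G_0\to G_2$, both $c_{\bar\omega}c_\omega$ and $c_\omega c_{\bar\omega}$ are homotopic to $\iota^2$. Since $q\geq2$, this endomorphism is invertible.
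\end{proof}

\begin{theorem}\label{glue}
Assume \eqref{hyp}. Let $K$ be a compact metric space of dimension at most $q$, and let $\varphi:K\to X$ be a continuous map such that $d(y,\varphi(z))<\rho$ for all $z\in K$. Then, for every $z\in K$ and every field $\FF$, the induced map
\[
H_*(\Omega(K,z);\FF)\to H_*(\Omega(X,\varphi(z));\FF)
\]
has finite rank.
\end{theorem}

\begin{proof}
Choose the cover \eqref{cover} so fine that on each $V_j$ there is a continuous family of paths $\sigma_j(z)$ of duration $\rho$ from $\varphi(z)$ to $y$. This is possible because, on a small piece of $V_j$ with a marked point $z_0$, we may follow the unique shortest path from $\varphi(z)$ to $\varphi(z_0)$ and then a fixed shortest path to $y$. Put $W_j=V_0\cup\dots\cup V_j$.

By induction on $j=0,\dots,q$, we construct a space $E_j$ and continuous maps $\pi:E_j\to W_j$ and $e_j:E_j\to P_{a_j+\rho}$ with the following properties.
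\begin{itemize}
\item[(a)] The map $\pi$ is a quasifibration over every open subset of $W_j$.
\item[(b)] For every $v\in E_j$, the path $e_j(v)$ ends at $\varphi(\pi(v))$.
\item[(c)] If $j<q$, $z\in W_j$ and $\sigma$ is a path of duration $\rho$ from $\varphi(z)$ to $y$, then the map
\[
(E_j)_z\to G_{j+1},\qquad v\mapsto e_j(v)\,\sigma,
\]
is a weak equivalence.
\end{itemize}
We start with $E_0=V_0\times G_0$ and $e_0(z,\gamma)=\gamma\,\overline{\sigma_0(z)}$. Here (c) is Lemma \ref{loops}.

Let $1\leq j\leq q$ and $O=W_{j-1}\cap V_j$. Writing $z=\pi(v)$, we define
\[
\tau:E_{j-1}|_O\to O\times G_j,\qquad \tau(v)=\big(z,\ e_{j-1}(v)\,\sigma_j(z)\big).
\]
By (c), $\tau$ is a weak equivalence on each fiber. By (a) and (Q2), it is also a weak equivalence over each open subset of $O$. Let $E_j$ be the double mapping cylinder of
\[
E_{j-1}\hookleftarrow E_{j-1}|_O\xrightarrow{\ \tau\ }V_j\times G_j,
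\]
with its natural projection to $W_j$. On its three parts we set
\begin{align*}
e_j(v)&=e_{j-1}(v)\,1_{2\rho}, && v\in E_{j-1},\\
e_j(v,\theta)&=e_{j-1}(v)\,\sigma_j(z)^\theta\,\overline{\sigma_j(z)^\theta}, && (v,\theta)\in E_{j-1}|_O\times I,\\
e_j(z,\gamma)&=\gamma\,\overline{\sigma_j(z)}, && (z,\gamma)\in V_j\times G_j.
\end{align*}
All these paths have duration $a_j+\rho$, and the definitions agree at $\theta=0$ and at $\theta=1$. So $e_j$ is continuous and satisfies (b).

The part of $E_j$ over an open set, or over a point, is the double mapping cylinder of the corresponding parts of the three spaces. If $U\subset W_{j-1}$ is an open set or a point, then $E_{j-1}|_U\to E_j|_U$ is a weak equivalence by (Q3). If $U\subset V_j$ is an open set or a point, then $E_j|_U$ is an ordinary mapping cylinder and deformation retracts onto $U\times G_j$. By (Q2), $\pi$ is a quasifibration over every open subset of $W_{j-1}$ and over every open subset of $V_j$. Now (Q1) gives (a).

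To check (c) for $j<q$, it is enough to restrict the map in question to $\{z\}\times G_j$ if $z\in V_j$, and to $(E_{j-1})_z$ if $z\in W_{j-1}$. In the first case we obtain $c_\omega$ with $\omega=\overline{\sigma_j(z)}\,\sigma$, and Lemma \ref{loops} applies. In the second case we obtain $v\mapsto e_{j-1}(v)\,1_{2\rho}\,\sigma$, which is homotopic to $v\mapsto\iota(e_{j-1}(v)\,\sigma)$. This is a weak equivalence by \eqref{hyp} and the inductive hypothesis. The construction is complete.

Put $E=E_q$ and $e=e_q$. Fix $z\in K$, and let $\Phi_z$ be the homotopy fiber of $\pi:E\to K$. By (b), concatenation defines a map
\[
e':\Phi_z\to C(x,\varphi(z)),\qquad e'(v,\alpha)=e(v)\,(\varphi\circ\alpha).
\]
On the fiber $E_z$ this map is homotopic to $e$, whose values are paths of duration $a_q+\rho$. By Lemma \ref{finite}, applied with $\varphi(z)$ in place of $y$, the restriction of $e'$ to $E_z$ has finite rank on homology. Since $E_z\to\Phi_z$ is a weak equivalence, $e'$ itself has finite rank.

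Finally, choose $v_0\in E_z$. The restriction of $e'$ to $\{v_0\}\times\Omega(K,z)$ is the map $\alpha\mapsto\varphi\circ\alpha$ followed by concatenation with the fixed path $e(v_0)$. This concatenation is a homotopy equivalence $\Omega(X,\varphi(z))\to C(x,\varphi(z))$, and the theorem follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lengths of weak geodesics with assigned end points}\label{sec4}

We now prove the main results. For a point $y$ of a compact metric space, $R(y)$ denotes the largest distance from $y$ to another point. If $D$ is the diameter, then $R(y)\leq D\leq 2R(y)$.

\begin{theorem}\label{metric}
Let $X$ have unique short geodesics, and let $q\geq2$ be an integer. Assume one of the following:
\begin{itemize}
\item[(i)] $X$ is not contractible and $\dim X\leq q$;
\item[(ii)] $q$ is odd and $\pi_q(X)\otimes\QQ\neq0$.
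\end{itemize}
Then for all $x,y\in X$ and every $\ell\geq d(x,y)$ there is a geodesic from $x$ to $y$ whose length lies in $(\ell,\ell+2qR(y)]$.
\end{theorem}

\begin{proof}
Suppose that there is none. Put $R=R(y)>0$ and $T=\ell+2qR+1$. The set $\Sigma$ of Lemma \ref{deform} is compact and misses $(\ell,\ell+2qR]$. So it misses $(\ell,b]$ for some $b$ with $\ell+2qR<b\leq T$. Choose $a>\ell$ and $\rho>R$ such that $a+2q\rho\leq b$. Then \eqref{hyp} holds, and Theorem \ref{glue} applies to every continuous map from a compact metric space of dimension at most $q$ to $X$.

In case (i) we apply it to the identity of $X$. We find that the loop space of $X$ has finite-dimensional homology over every field, which contradicts Lemma \ref{serre}.

In case (ii) we apply it to a map $\varphi:\Sph^q\to X$ of infinite order in $\pi_q(X)$. By the Milnor--Moore theorem \cite[Appendix]{MM}, the rational homology of the identity component of the loop space of $X$ is the enveloping algebra of its rational homotopy Lie algebra. The map $\varphi$ defines a nonzero element of this Lie algebra, of even degree $q-1$. All its powers are nonzero by the Poincar\'e--Birkhoff--Witt theorem, and all of them come from the loop space of $\Sph^q$. This contradicts Theorem \ref{glue}.
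\end{proof}

\begin{theorem}\label{main}
Let $S$ be a compact, connected, noncontractible prox-regular subset of a Riemannian manifold, with intrinsic distance $d$. Let $n\geq2$ be an integer with $\dim S\leq n$. Then for all $x,y\in S$ and every $\ell\geq d(x,y)$ there is a weak geodesic on $S$ from $x$ to $y$ whose length lies in $(\ell,\ell+2nR(y)]$.

Moreover, for every $k\geq 1$ there are $k$ weak geodesics on $S$ from $x$ to $y$ whose lengths satisfy
\[
\ell_1<\dots<\ell_k\leq d(x,y)+2n(k-1)R(y).
\]
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{prox} and Theorem \ref{metric}. For the second one, start with a shortest path, of length $\ell_1=d(x,y)$, and apply the first assertion with $\ell=\ell_1,\ell_2,\dots$ in turn.
\end{proof}

\begin{corollary}\label{closed}
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$ and diameter $D$. For every $k\geq1$, any two points of $M$ are joined by $k$ geodesics of pairwise different lengths, each at most $(2n(k-1)+1)D$.
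\end{corollary}

\begin{proof}
Take $S=M$, which is not contractible because $H_n(M;\mathbb Z/2)\neq0$.
\end{proof}

As in Serre's theorem, different geodesics may have the same image, and the constant curve is counted when $x=y$. A round sphere, with two points which are neither equal nor antipodal, shows that the linear growth in $k$ cannot be improved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Optimality of the constant}\label{sec5}

In this section we show that the constant $2n$ in the gap estimate is optimal, already for smooth spheres. The example is shaped like a cup. Its bottom is an $n$-simplex with a metric in which every point is close to a facet. Its $n+1$ walls have height one, and its rim is shrunk to a point $p$. We shall see that a short geodesic loop at $p$ would have to run along the full height of every wall.

Fix $n\geq2$ and a small $\eps>0$. Let
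\[
\Delta=\Big\{x\in\RR^{n+1}: x_0,\dots,x_n\geq0,\ \sum x_j=1\Big\},
\]
with vertices $v_0,\dots,v_n$ and barycenter $b$. We work in a small convex neighborhood of $\Delta$ in the hyperplane $\sum x_j=1$, and define there
\begin{equation}\label{eta}
w(x)=\Big(\sum_{j<k}\frac1{x_j+x_k+\eta}\Big)^{-1},\qquad\text{where}\quad \eta=\frac{\eps\,e^{-10n/\eps}}{20n(n+1)}.
\end{equation}
The function $w$ is positive and concave, being a multiple of a harmonic mean of positive affine functions. With $|\cdot|$ the Euclidean norm, we have
\begin{equation}\label{wbounds}
n^{-2}\min_{j<k}(x_j+x_k+\eta)\leq w\leq\min_{j<k}(x_j+x_k+\eta),\qquad |dw|\leq2.
\end{equation}
We consider the metric and the vector fields
\[
g=\eps^2w^{-2}|dx|^2,\qquad Y_i(x)=x-v_i\quad(0\leq i\leq n).
\]
The norm and the connection of $g$ are denoted by $\|\cdot\|$ and $\nabla$.

\begin{lemma}\label{simplex}
The metric $g$ has the following properties.
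\begin{itemize}
\item[(i)] There are positive functions $\lambda_i$ such that $g(\nabla_vY_i,v)=\lambda_i\|v\|^2$ for every tangent vector $v$.
\item[(ii)] Every facet of $\Delta$ is strictly convex, as a part of the boundary of $\Delta$.
\item[(iii)] Every point of $\Delta$ is joined to $\partial\Delta$ by a segment of $g$-length at most $3n^2\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
The Lie derivative of $g$ along $Y_i$ is $2\lambda_ig$, where
\[
\lambda_i(x)=\frac{w(x)+dw_x(v_i-x)}{w(x)}\geq\frac{w(v_i)}{w(x)}>0
\]
by concavity. This proves (i).

Since $g$ is conformal to the Euclidean metric, (ii) means that $w$ has positive derivative along the inward Euclidean normal of each facet. On the facet $x_0=0$ we take the normal $\nu=(1,-1/n,\dots,-1/n)$ and find
\[
\frac{n\,dw(\nu)}{w^2}=(n-1)\sum_{k=1}^n\frac1{(x_k+\eta)^2}-\sum_{1\leq k<l\leq n}\frac2{(x_k+x_l+\eta)^2}.
\]
This is positive, because $2(x_k+x_l+\eta)^{-2}\leq(x_k+\eta)^{-2}+(x_l+\eta)^{-2}$, with strict inequality when $x_k+x_l>0$.

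For (iii), let $m=x_j>0$ be the smallest coordinate of an interior point $x$. Move from $x$ directly away from $v_j$. The facet $x_j=0$ is reached after a Euclidean length at most $3m$. The other coordinates increase on the way, so $w\geq m/n^2$ along the segment.
\end{proof}

Let $u_j$ be a smooth function with the same sign as $x_j$ which, near the $j$-th facet, equals the signed $g$-distance from the hyperplane $x_j=0$. For a small number $\kappa\in(0,1/7)$, chosen after $\eps$, consider the strips
\[
T_j=\{x\in\Delta: u_j(x)\leq\kappa\}.
\]
If $\kappa$ is small enough, then $u_j$ is the signed distance near $T_j$, and on $T_j$ we have
\begin{equation}\label{strip}
\hess u_j\leq0,\qquad Y_iu_j\geq0\ \ (i\neq j),\qquad du_j(x-b)\leq-c,\qquad x_j<\eta/2,
\end{equation}
with $c>0$ independent of $\kappa$. The first inequality follows from Lemma \ref{simplex}(ii). For the second one, $Y_i$ is tangent to the hyperplane $x_j=0$, and $g(Y_i,\nabla u_j)$ increases along the geodesics normal to it by Lemma \ref{simplex}(i). The last two hold by continuity.

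Choose a smooth convex function $\psi:\RR\to[0,\infty)$ with $\psi(0)=1$, $\psi'<0$ on $(-\infty,\kappa)$ and $\psi=0$ on $[\kappa,\infty)$. Put
\[
\Psi=\sum_{j=0}^n\psi(u_j),\qquad Z=\{x\in\Delta:\Psi(x)=1\},
\]
\[
N=\{(x,h)\in\Delta\times\RR:\Psi(x)+\psi(h)=1\}.
\]
By \eqref{strip}, $\hess\Psi\geq0$ on $\Delta$, and $\Psi$ has positive derivative along the rays from $b$ wherever $\Psi>0$. Also $\Psi(b)=0$, $\Psi\geq1$ on $\partial\Delta$, and $\Psi>1$ outside $\Delta$. It follows that $Z$ and $N$ are smooth hypersurfaces. Radial projection from $(b,1)$ identifies $N\cap\{h\leq1\}$ with a closed hemisphere and $Z\times\{1\}$ with its equator. The part of $N$ where $h\geq\kappa$ is $Z\times[\kappa,\infty)$. The part where $h\leq\kappa$ is a graph over $\{\Psi\leq1\}$, on which $h=0$ exactly where $\Psi=0$.

Let $f$ be a smooth nonincreasing function on $(-\infty,1+\kappa)$ such that
\[
f(h)=1\quad(h\leq1),\qquad f(h)=\frac{1+\kappa-h}{\kappa}\quad(h\geq1+\kappa/2).
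\]
We give $M_0=N\cap\{h<1+\kappa\}$ the metric induced by $f(h)^2g+dh^2$. Its completion is obtained by adding one point $p$. In terms of $\varrho=1+\kappa-h$, the metric for $\varrho\leq\kappa/2$ is the cone metric
\begin{equation}\label{cone}
d\varrho^2+\varrho^2\kappa^{-2}g|_Z,
\end{equation}
with vertex $p$.

\begin{lemma}\label{radius}
If $\kappa$ is small enough, every point of $M_0$ is at distance at most $1+4n^2\eps$ from $p$.
\end{lemma}

\begin{proof}
A point with $h\geq\kappa$ is at distance at most $1$ from $p$. Suppose that $h<\kappa$ and $x\in T_j$ for some $j$. By \eqref{strip}, the ray from $b$ through $x$ reaches $Z$ within a $g$-distance $O(\kappa)$ of $x$. Along the lift of this segment to $N$, the function $h$ is monotone and ends with the value $\kappa$. So the lift has length $O(\kappa)$. Finally, if $x$ lies in no strip, then $h=0$, and by Lemma \ref{simplex}(iii) we can reach a strip by a path in $N\cap\{h=0\}$ of length at most $3n^2\eps$.
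\end{proof}

In the next two lemmas, $\gamma=(x,h):(0,L)\to M_0$ is a geodesic of unit speed which tends to $p$ at both ends. In the region $h>\kappa$ the quantity $f^2\|\dot x\|$ is locally constant along $\gamma$, and it is at most $f$. Hence $\dot x=0$ near $t=0$ and near $t=L$.

\begin{lemma}\label{all}
For every $i$ there is $t\in(0,L)$ such that $u_i(x(t))<\kappa$.
\end{lemma}

\begin{proof}
Let $D_t$ be the covariant derivative of $g$ along $x$. The geodesic equation on the hypersurface $M_0$ gives
\[
D_t(f^2\dot x)=-\beta\,\nabla\Psi,\qquad
\beta=\frac{f^2\hess\Psi(\dot x,\dot x)+\psi''(h)\dot h^2}{\|\nabla\Psi\|^2+\psi'(h)^2}\geq0.
\]
The value of $\beta$ is found by differentiating $\Psi(x)+\psi(h)=1$ twice, separately where $h<1$, so that $f=1$, and where $h>\kappa$, so that $\psi(h)=0$. Thus $Q=f^2g(\dot x,Y_i)$ satisfies
\[
\dot Q=\lambda_if^2\|\dot x\|^2-\beta\,Y_i\Psi.
\]
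Suppose that $u_i(x(t))\geq\kappa$ for all $t$. Then \eqref{strip} gives
\[
Y_i\Psi=\sum_{j\neq i}\psi'(u_j)\,Y_iu_j\leq0
\]
along $\gamma$, so $\dot Q\geq\lambda_if^2\|\dot x\|^2$. Since $Q$ vanishes near both ends, $\dot x=0$ everywhere. Then $h$ is strictly monotone, and $\gamma$ cannot return to $p$.
\end{proof}

\begin{lemma}\label{long}
We have $L\geq2n$.
\end{lemma}

\begin{proof}
Suppose that $L<2n$. We first show that $x(t)$ never lies in two strips at once.

Where $h\leq1+\kappa/2$ we have $\|\dot x\|\leq2$. A geodesic in a cone sweeps an angle at most $\pi$. So, by \eqref{cone}, each visit of $\gamma$ to the region $h>1+\kappa/2$ adds at most $\pi\kappa$ to the $g$-length of $x$. Where $h>\kappa$ we have $\ddot h=ff'\|\dot x\|^2\leq0$. Therefore $h$ descends to $\kappa$ between two such visits, which takes time at least $1$, and there are at most $2n$ visits. Hence the $g$-length of $x$ is at most $4n+2n\pi\kappa\leq5n$.

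By \eqref{wbounds}, $\|d\log w\|\leq2/\eps$. So, with maxima and minima taken along $x$, we have $\max w\leq e^{10n/\eps}\min w$, and the Euclidean length of $x$ is at most $(5n/\eps)\max w$. On the other hand, some coordinate $x_i$ is initially at least $1/(n+1)$. By Lemma \ref{all} and \eqref{strip}, it later becomes smaller than $\eta/2<1/(2n+2)$. It follows that
\[
\frac1{2n+2}\leq\frac{5n}{\eps}\,e^{10n/\eps}\min w.
\]
By \eqref{eta}, this says that $\min w\geq2\eta$. But on $T_j\cap T_k$, $j\neq k$, we have $w\leq x_j+x_k+\eta<2\eta$. This proves the claim.

For each $j$, use Lemma \ref{all} to choose a component $J_j$ of the open set $\{t:u_j(x(t))<\kappa\}$. By the claim, the $n+1$ intervals $J_j$ are disjoint. At an end point of $J_j$ which lies in $(0,L)$ we have $u_j=\kappa$ and $u_k>\kappa$ for $k\neq j$, so $h=0$ there. Since $|\dot h|\leq1$, an interval $J_j$ with one end at $0$ or $L$ has length at least $1$. There are at most two such intervals.

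Consider now an interval $J_j$ with both ends in $(0,L)$, and suppose that $h<1$ on it. Near the corresponding arc of $\gamma$, the hypersurface $N$ is given by $\psi(u_j)+\psi(h)=1$. In Fermi coordinates with $u=u_j$ we have $g=du^2+g_u$, where $\partial_ug_u\leq0$ by \eqref{strip}. Let $s$ be arc length on the plane curve $\psi(u)+\psi(h)=1$, measured from $(u,h)=(\kappa,0)$ in the direction of increasing $h$. Then $u$ is a nonincreasing function of $s$, and the metric of $M_0$ is $ds^2+g_{u(s)}$. Therefore
\[
\hess s=\tfrac12\,\partial_s\,g_{u(s)}\geq0,
\]
and $s\circ\gamma$ is convex on $J_j$. This is impossible, since $s\circ\gamma$ is positive on $J_j$ and vanishes at its ends.

So $h$ rises from $0$ to at least $1$ and returns to $0$ on each such interval, which therefore has length at least $2$. Altogether $L\geq 2+2(n-1)=2n$, a contradiction.
\end{proof}

\begin{theorem}\label{sharp}
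For every $n\geq2$ and every $\delta\in(0,1)$ there are a smooth Riemannian metric on $\Sph^n$ and a point $p$ with $R(p)=1$ such that every nonconstant geodesic loop at $p$ has length greater than $2n-\delta$. Moreover, each point near $p$ is joined to $p$ by only one geodesic of length at most $2n-\delta$.
\end{theorem}

\begin{proof}
For $z\in Z$, let $\gamma_z$ be the maximal unit speed geodesic of $M_0$ which leaves $p$ along the generator of the cone through $z$. If it is defined only for a finite time, it tends to $p$ at the end. By Lemma \ref{long}, it is therefore defined on $(0,2n)$. The set
\[
\{\gamma_z(t): z\in Z,\ \kappa/2\leq t\leq2n-\eps\}
\]
is compact in $M_0$, so it misses $\{\varrho\leq\varrho_0\}$ for some $\varrho_0\in(0,\kappa/2)$.

Identify $Z$ with $\Sph^{n-1}$ by radial projection from $b$. On $\{\varrho\leq\varrho_0\}$ replace \eqref{cone} by $d\varrho^2+\varrho^2\hat g_\varrho$, where $\hat g_\varrho$ is a smooth family of metrics on $Z$, equal to the unit round metric near $\varrho=0$ and to $\kappa^{-2}g|_Z$ near $\varrho=\varrho_0$. This gives a smooth metric on $M_0\cup\{p\}=\Sph^n$.

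The distances from $p$ are unchanged, so $1\leq R(p)\leq1+4n^2\eps$ by Lemma \ref{radius}. Up to time $2n-\eps$, the geodesics from $p$ are still the curves $\gamma_z$. They leave the ball $\{\varrho\leq\varrho_0\}$ radially and do not come back to it. It remains to take $\eps$ small and to rescale the metric so that $R(p)=1$.
\end{proof}

\begin{corollary}\label{dimension}
Let $n\geq2$, and let $c_n$ be the least constant such that any two points of any closed connected Riemannian $n$-manifold of diameter $D$ are joined by two geodesics of length at most $c_nD$. Then $c_n\geq n$. In particular, the length of the $k$-th shortest geodesic, $k\geq2$, admits no bound depending only on $k$ and $D$.
\end{corollary}

\begin{proof}
The spheres of Theorem \ref{sharp} have diameter at most $2$.
\end{proof}

Together with \cite{NR2}, this gives $n\leq c_n\leq2n$. Thus the bound of Corollary \ref{closed} has the right order in $k$ for fixed $n$, and in $n$ for fixed $k\geq2$. We do not know whether the product $nk$ is needed when both are large.

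%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
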